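\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,boxed]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GSp}{GSp}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\coAM}{\mathsf{coAM}}

\title{Isomorphism of algebras over number fields is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

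\begin{abstract}
We prove that deciding whether two algebras given by structure constants are isomorphic is NP-hard over \(\Q\), and over every global field of characteristic different from \(2\). The reduction is deterministic and unconditional. It produces commutative algebras which are isomorphic over every completion, together with an isomorphism over a fixed quadratic extension. Hence, unless \(\NP\subseteq\BQP\), the polynomial quantum algorithm known for central simple algebras has no counterpart for general algebras. Over \(\Q\), assuming the generalised Riemann hypothesis, the problem is NP-complete on a natural class containing our examples. We also prove NP-hardness of the descent of quaternion algebras, tensor isomorphism, equivalence of cubic forms and conjugacy in groups of symplectic similitudes.
\end{abstract}

\section{Introduction}

The \emph{algebra isomorphism problem} over a field \(k\) asks whether two finite-dimensional associative \(k\)-algebras, each given by structure constants, are isomorphic. Its search version asks for an isomorphism. Over a number field, the best understood case is that of central simple algebras. There, local invariants settle the decision problem, and the search problem comes down to the \emph{explicit isomorphism problem}, in which one of the algebras is a full matrix algebra. Kutas and Montessinos \cite{KM} gave a polynomial quantum algorithm for the latter, assuming the generalised Riemann hypothesis (GRH). They turn the problem into a multiplicative equation in Amitsur cohomology, and solve that equation in a group of \(S\)-units, for a small set \(S\) of places which is known in advance.

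One would like to know whether quantum computers can treat all algebras over number fields. The general problem has a geometric part, which is to find an isomorphism over an extension of \(k\), and an arithmetic part, which is to descend to \(k\). The central simple case suggests that the arithmetic part should always reduce to factoring, class groups and units, for which polynomial quantum algorithms exist under GRH \cite{BS}. Complexity theory also suggests that the problem should be easier than satisfiability. Isomorphism of graphs, of finite rings and of algebras over finite fields lies in \(\coAM\), so none of these problems is NP-hard unless the polynomial hierarchy collapses \cite{BHZ,KS}.

We show that both expectations are wrong. Over \(\Q\), the reason can be stated briefly. An isomorphism between two of our algebras involves a single scalar \(\lambda\in\Q^\times\), which must be, up to prescribed signs, a sum of two squares in each of several number fields of degree \(8\). The reciprocity law forces some prime to occur in \(\lambda\). Each field then imposes one clause on the Legendre symbols of this prime, and these symbols form a satisfying assignment.

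\subsection{Our contributions}

Fix a global field \(k\) of characteristic different from \(2\). Our main result, Theorem~\ref{thm:main}, is the following.

\begin{quote}
\emph{The algebra isomorphism problem over \(k\) is NP-hard. It remains so for commutative local algebras with \(\m^3=0\) and \(\dim\m^2=2\) which are isomorphic over every completion of \(k\), even when an isomorphism over a fixed quadratic extension of \(k\) is part of the input.}
\end{quote}

Over \(\Q\), the structure constants are integers bounded by a polynomial in the dimension, so the difficulty has nothing to do with factoring the input.

In Section~\ref{sec:descent}, we prove that it is NP-hard to decide whether quaternion algebras over several extensions of \(k\) come from one quaternion algebra over \(k\). The same argument shows that it is NP-hard to decide whether the second Amitsur cohomology group of an \'etale algebra is nontrivial. In Section~\ref{sec:algebras}, we deduce the main theorem. We also prove that over \(\Q\), under GRH, the isomorphism problem is NP-complete for a natural class of algebras containing our examples (Theorem~\ref{thm:complete}). This is the only use of GRH. In Section~\ref{sec:other}, we extend the hardness result to \(3\)-tensors, cubic forms, nilpotent Lie algebras, matrix algebras with two involutions, conjugacy in \(\GSp_{2r}(k)\) and commensurability of nilpotent groups.

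We prove no upper bound for arbitrary algebras. Nor do we decide whether \(M_n(\Q)\) can be split in classical polynomial time with a factoring oracle.

\subsection{Related works}

We know of two earlier lower bounds for algebra isomorphism over \(\Q\). R\'onyai \cite{Ronyai} showed, under GRH and with randomised reductions, that recognising \(M_2(\Q)\) is as hard as quadratic residuosity. Graph isomorphism reduces to algebra isomorphism \cite{AS05,KS}, and Agrawal and Saxena \cite{AS06} reduced the commutative case of the latter to the equivalence of cubic forms. Quadratic residuosity and graph isomorphism both lie in \(\NP\cap\coAM\).

Grochow and Qiao \cite{GQ} proved that many isomorphism problems are equivalent to tensor isomorphism. Over \(\Z\), Grochow, Qiao, Stange and Sun \cite{GQSS} showed that isomorphism of \(2\times2\times2\) tensors is equivalent to principality testing in real quadratic orders, and so lies in \(\BQP\). Huffstutler \cite{Huff} extended this upper bound to \(2\times3\times3\) tensors. NP-hardness is known for some problems about homomorphisms of orders \cite{Spelier}.

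For central simple algebras, the algorithm of \cite{IRS} runs in polynomial time with factoring oracles when the base field and the degree are fixed. The algorithm of \cite{Kutas} splits quaternion algebras over quadratic fields by descending them to \(\Q\).

Several ingredients of our proof have appeared elsewhere. Fein, Kantor and Schacher \cite{FKS} related relative Brauer groups of global fields to fixed-point-free elements of Galois groups. Cameron and Wu \cite{CW} proved that it is NP-complete to decide whether a permutation group has a fixed-point-free element, and Lemma~\ref{lem:satisfying} is an arithmetic version of that fact. The description of pairs of quadratic forms by forms over field extensions is classical \cite{Waterhouse}. Similarity of quadratic forms satisfies the Hasse principle \cite{Ono}, whereas Cortella \cite{Cortella} showed that similarity of general bilinear forms does not.

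\section{Preliminaries}

\subsection{Algorithmic preliminaries}

Throughout, \(k\) is a fixed global field of characteristic different from \(2\). We view it as a finite separable extension of \(k_0=\Q\) or \(k_0=\F_p(T)\), and encode its elements by their coordinates in a fixed basis over \(k_0\). Algebras are associative and unital, except when they are called Lie algebras. NP-hardness always refers to deterministic polynomial-time many-one reductions.

By a \emph{formula} we mean a nonempty conjunction of distinct clauses, each of which is a disjunction of three literals in three distinct variables. We assume that every variable occurs. Satisfiability of formulas is NP-complete \cite{GJ}. A clause is \emph{positive} if none of its literals is negated.

The next two facts are needed only in Section~\ref{sec:upper}.

\begin{fact}\label{fact:isometry}
Given a number field \(K\) and two nondegenerate diagonal quadratic forms over \(K\), the problem of deciding whether they are isometric is in \(\NP\).
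\end{fact}

\begin{proof}
We may assume that \(K\) is defined by a monic \(P\in\Z[X]\) and that the diagonal entries are integral. Let \(D\) be the product of \(2\), the discriminant of \(P\) and the norms of the entries. The certificate consists of the factorisation of \(D\), from which the ring of integers can be computed \cite{BL}, and of the prime ideals dividing \(D\). By the Hasse--Minkowski theorem, it suffices to compare the dimensions, the determinants modulo squares, the signatures, and the Hasse invariants at these primes. Squares are recognised by factoring polynomials over \(K\) \cite{Lenstra}, and Hilbert symbols are computed in polynomial time in \cite{VoightId}.
\end{proof}

\begin{fact}[\cite{LO,Serre}]\label{fact:LO}
Assume GRH. Let \(M\ne\Q\) be a Galois number field of degree \(N\), and let \(S\) be its set of ramified primes. Every conjugacy class of its Galois group is the Frobenius class of a prime \(p\notin S\) with
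\[p\le cN^2\Bigl(\log N+\sum_{q\in S}\log q\Bigr)^2,\]
where \(c\) is an absolute constant.
\end{fact}

\subsection{Quaternion algebras over global fields}

We write \((d,b)_L\) for the quaternion algebra over a field \(L\) with anticommuting generators of squares \(d\) and \(b\). The following two facts are standard; see \cite[Chapter III]{Lam} and \cite[Chapters 13 and 14]{Voight}.

\begin{fact}\label{fact:quat}
Let \(L\) be a field of characteristic different from \(2\), and let \(d,b,\lambda\in L^\times\). The following are equivalent:
\begin{enumerate}
\item \((d,\lambda)_L\simeq(d,b)_L\);
\item \(\lambda=b(x^2-dy^2)\) for some \(x,y\in L\);
\item the forms \(\lambda\langle1,-d\rangle\) and \(b\langle1,-d\rangle\) are isometric.
\end{enumerate}
Moreover, the Brauer classes split by \(L(\sqrt d)\) are exactly the classes of the algebras \((d,\lambda)_L\) with \(\lambda\in L^\times\).
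\end{fact}

\begin{fact}\label{fact:global}
Taking the set of ramified places gives a bijection from the isomorphism classes of quaternion algebras over a global field to the finite sets of non-complex places of even cardinality.

Let \(Q\) be a quaternion algebra over \(k\), let \(K/k\) be finite and separable, and let \(w\) be a place of \(K\) above \(v\). Then \(Q\otimes_kK\) is ramified at \(w\) if and only if \(Q\) is ramified at \(v\) and \([K_w:k_v]\) is odd.
\end{fact}

We apply this to fields \(K=k(\sqrt{c_1},\dots,\sqrt{c_r})\). For these, the local degree is odd exactly when \(v\) splits completely, that is, when every \(c_i\) is a square in \(k_v\). We also need a special case of the Chebotarev density theorem.

\begin{fact}\label{fact:cheb}
Let \(c_1,\dots,c_r\in k^\times\) be independent modulo squares, and let \(I\subseteq\{1,\dots,r\}\). There are infinitely many non-archimedean places \(v\) of odd residue characteristic at which all the \(c_i\) are units, and such that \(c_i\) is a nonsquare in \(k_v\) exactly for \(i\in I\).
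\end{fact}

\section{Descent of quaternion algebras}\label{sec:descent}

In this section, we attach to a formula a family of quaternion algebras over extensions of \(k\). The family descends to \(k\) exactly when the formula is satisfiable.

\subsection{Frames}

We first choose some data which depend only on \(k\).

\begin{definition}
A \emph{frame} consists of elements \(d,e\in k^\times\), two distinct places \(v_0,v_1\) of \(k\), and a sequence \(a_1,a_2,\dots\) in \(k^\times\), with the following properties.
\begin{enumerate}
\item[(F1)] The algebra \((d,e)_k\) is ramified exactly at \(v_0\) and \(v_1\).
\item[(F2)] Every \(a_i\) is a square in \(k_{v_0}\) and a nonsquare in \(k_{v_1}\).
\item[(F3)] If \(d\) is a nonsquare in \(k_v\), then for every \(i\) with at most one exception, one of \(a_i\) and \(da_i\) is a square in \(k_v\).
\item[(F4)] The elements \(d,a_1,a_2,\dots\) are independent modulo squares.
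\end{enumerate}
\end{definition}

By (F1), the element \(d\) is a nonsquare at \(v_0\) and at \(v_1\).

\begin{lemma}\label{lem:frame}
The field \(k\) has a frame for which \(a_1,\dots,a_n\) can be computed in time polynomial in \(n\). For \(k=\Q\), one may take \(d=e=-1\), \(v_0=\infty\) and \(v_1=2\), and let \(a_i\) be the \(i\)th prime congruent to \(7\) modulo \(8\).
\end{lemma}

\begin{proof}
Consider first the stated data for \(\Q\). Properties (F1), (F2) and (F4) are clear. Property (F3) holds at \(\infty\) because \(a_i>0\), and at \(2\) because \(-a_i\equiv1\pmod8\). At an odd prime, \(d\) and all but at most one of the \(a_i\) are units. There are only two classes of units modulo squares, so (F3) holds there too. The prime number theorem for arithmetic progressions gives \(a_n=O(n\log n)\).

For general \(k\), let \(R=\Z\) or \(R=\F_p[T]\), and take primes of \(R\) to be positive or monic respectively. Choose distinct primes \(p_0,p_1\) of \(R\) which do not divide \(2\) and split completely in \(k\). Let \(v_0,v_1\) be places above them, and let \(d\in R\) be a quadratic nonresidue modulo both. By Fact~\ref{fact:global}, the quaternion algebra ramified exactly at \(v_0\) and \(v_1\) is split by \(k(\sqrt d)\). By Fact~\ref{fact:quat}, it has the form \((d,e)_k\). This gives (F1).

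Let \(a_1,a_2,\dots\) list, by increasing size, the primes \(a\) of \(R\) which are unramified in \(k\) and satisfy
\[a\equiv1\pmod{8dp_0},\qquad a\equiv d\pmod{p_1}.\]
If \(R=\F_p[T]\), we keep only those of even degree. The two moduli are coprime. By the prime number theorem for arithmetic progressions (see \cite[Chapter 4]{Rosen} for polynomials), we have \(a_n=O(n\log n)\), respectively \(\deg a_n=O(\log n)\). An exhaustive search therefore finds \(a_1,\dots,a_n\) in polynomial time.

The congruences give (F2). If \(v\) lies above the infinite place of \(k_0\) or above a prime factor of \(2d\), then every \(a_i\) is a square in \(k_v\). At any other place, the residue characteristic is odd, and \(d\) and all but at most one of the \(a_i\) are units. This proves (F3). Finally, at a place above \(a_i\), the element \(a_i\) has valuation \(1\), while \(d\) and the other \(a_j\) are units. Since \(d\) is not a square in \(k\), (F4) follows.
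\end{proof}

We fix such a frame from now on. Over \(\Q\), we use the explicit one.

\subsection{Formulas and quaternion algebras}\label{sec:encoding}

Let \(\Psi\) be a formula with \(m\) clauses in the variables \(x_1,\dots,x_n\). Make a second copy of \(\Psi\) in the variables \(x_{n+1},\dots,x_{2n}\), and let \(C_1,\dots,C_{2m}\) be the clauses of the two copies together. The second copy serves to absorb the exception allowed in (F3).

We attach to each literal an element of \(k^\times\) by setting \([x_i]=a_i\) and \([\neg x_i]=da_i\). For \(1\le j\le2m\), define
\[
K_j=k\bigl(\sqrt{[\ell]}:\ell\in C_j\bigr),\qquad
b_j=\begin{cases}e&\text{if \(C_j\) is positive,}\\1&\text{otherwise,}\end{cases}
\qquad B_j=(d,b_j)_{K_j}.
\]

\begin{lemma}\label{lem:clauses}
The following hold.
\begin{enumerate}
\item The extensions \(K_j/k\) have degree \(8\) and are pairwise non-isomorphic.
\item The place \(v_0\) splits completely in \(K_j\) if and only if \(C_j\) is positive.
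\item The algebra \(B_j\) is ramified at a place \(w\) if and only if \(C_j\) is positive and \(w\) lies above \(v_0\).
\end{enumerate}
\end{lemma}

\begin{proof}
By (F4), the elements \([\ell]\) for \(\ell\in C_j\) generate a group of order \(8\) modulo squares. They are the only elements of that group which involve exactly one \(a_i\). So the group determines the clause, and Kummer theory gives (1).

At \(v_0\), every \(a_i\) is a square and \(d\) is not. This gives (2).

If \(C_j\) is not positive, then \(B_j\) is split. If it is positive, then \(B_j=(d,e)_k\otimes_kK_j\). In that case \(v_0\) splits completely in \(K_j\) and, by (F2), \(v_1\) does not. Thus (3) follows from (F1) and Fact~\ref{fact:global}.
\end{proof}

Call a place \(v\) of \(k\) \emph{satisfying} if \(d\) is a nonsquare in \(k_v\) and \(v\) splits completely in none of the \(K_j\).

\begin{lemma}\label{lem:satisfying}
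If \(\Psi\) is satisfiable, there are infinitely many satisfying places. Otherwise there is none.
\end{lemma}

\begin{proof}
Take a satisfying assignment of \(\Psi\) and use it on both copies. By (F4) and Fact~\ref{fact:cheb}, there are infinitely many places \(v\) of odd residue characteristic at which \(d,a_1,\dots,a_{2n}\) are units, \(d\) is a nonsquare, and \(a_i\) is a nonsquare exactly when \(x_i\) is true. At such a place, \([\ell]\) is a nonsquare exactly when the literal \(\ell\) is true. Every clause has a true literal, so \(v\) is satisfying.

Conversely, let \(v\) be any satisfying place. By (F3), one of the two copies of \(\Psi\) has the property that, for each of its variables \(x_i\), one of \([x_i]\) and \([\neg x_i]\) is a square in \(k_v\). They are not both squares, because \(d\) is a nonsquare. We therefore get an assignment for that copy by declaring a literal \(\ell\) true when \([\ell]\) is a nonsquare in \(k_v\). Since \(v\) splits completely in no \(K_j\), every clause of that copy has a true literal.
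\end{proof}

\begin{theorem}\label{thm:descent}
The formula \(\Psi\) is satisfiable if and only if there is \(\lambda\in k^\times\) such that
\begin{equation}\label{eq:descent}
(d,\lambda)_{K_j}\simeq B_j\qquad\text{for all }j.
\end{equation}
In all cases, for every place \(v\) of \(k\) there is \(\lambda_v\in k_v^\times\) such that \((d,\lambda_v)_{K_{j,w}}\simeq B_j\otimes_{K_j}K_{j,w}\) for all \(j\) and all places \(w\) of \(K_j\) above \(v\).
\end{theorem}

\begin{proof}
Suppose that \(\Psi\) is satisfiable. By Lemma~\ref{lem:satisfying}, there is a satisfying place \(v\ne v_0\). Let \(Q\) be the quaternion algebra over \(k\) ramified exactly at \(v_0\) and \(v\). Since \(d\) is a nonsquare at both places, \(Q\) is split by \(k(\sqrt d)\), and so \(Q\simeq(d,\lambda)_k\) for some \(\lambda\). By Fact~\ref{fact:global}, the algebra \(Q\otimes_kK_j\) is unramified above \(v\), and it is ramified at the places above \(v_0\) exactly when \(v_0\) splits completely in \(K_j\). By Lemma~\ref{lem:clauses}, it has the same ramified places as \(B_j\). This proves \eqref{eq:descent}.

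Conversely, suppose that \(Q=(d,\lambda)_k\) satisfies \eqref{eq:descent}. If no clause is positive, then setting every variable to false satisfies \(\Psi\). Otherwise some \(B_j\) is ramified above \(v_0\), so \(Q\) is ramified at \(v_0\). The number of ramified places is even, so \(Q\) is also ramified at some \(v\ne v_0\). Then \(d\) is a nonsquare in \(k_v\). No \(B_j\) is ramified above \(v\), so by Fact~\ref{fact:global} the place \(v\) splits completely in no \(K_j\). Hence \(v\) is satisfying, and \(\Psi\) is satisfiable by Lemma~\ref{lem:satisfying}.

For the last assertion, take \(\lambda_v=1\) when \(v\ne v_0\). Both algebras are then split. Take \(\lambda_{v_0}=e\). If \(C_j\) is positive, the two algebras are equal. If it is not, both are split, since \([K_{j,w}:k_{v_0}]\) is even.
\end{proof}

\begin{cor}\label{cor:descent}
The following problems are NP-hard.
\begin{enumerate}
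\item Given a list of extensions of \(k\) of degree at most \(8\), and a quaternion algebra over each, decide whether all of these algebras arise by extension of scalars from one quaternion algebra over \(k\).
\item Given an \'etale \(k\)-algebra \(E\), decide whether the Amitsur cohomology group \(H^2_{Am}(k,E)\) is nontrivial.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take the algebras \(B_j\) together with \(M_2(k(\sqrt d))\), and apply Fact~\ref{fact:quat} and Theorem~\ref{thm:descent}.

For (2), recall that \(H^2_{Am}(k,E)\) is the kernel of \(\Br(k)\to\Br(E)\) \cite{RZ,KM}. Take \(E=k(\sqrt d)\times\prod_jK_j\). By Facts~\ref{fact:quat} and~\ref{fact:global}, the kernel consists of the classes of the quaternion algebras all of whose ramified places are satisfying. By Lemma~\ref{lem:satisfying}, it is nontrivial exactly when \(\Psi\) is satisfiable.
\end{proof}

\section{Isomorphism of algebras}\label{sec:algebras}

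By Fact~\ref{fact:quat}, condition \eqref{eq:descent} says that two quadratic forms over \(\prod_jK_j\) are similar, with a similarity factor in \(k\). We now express this as the isomorphism of two \(k\)-algebras.

\subsection{Local algebras and pencils of quadratic forms}\label{sec:pencils}

In this subsection only, \(k\) may be any field of characteristic different from \(2\). A \emph{pencil} on a vector space is a two-dimensional space of symmetric bilinear forms on it. Two pencils are \emph{equivalent} if some linear isomorphism pulls one back onto the other.

Let \(A\) be a commutative local \(k\)-algebra with residue field \(k\), whose maximal ideal satisfies \(\m^3=0\) and \(\dim\m^2=2\). Composing multiplication with the linear forms on \(\m^2\) gives a pencil on \(\m/\m^2\). If we choose a complement of \(\m^2\) in \(\m\), the multiplication table of \(A\) is read off from a basis of this pencil. Hence two such algebras are isomorphic if and only if their pencils are equivalent.

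Let \(F=k[\theta]\) be an \'etale algebra with a chosen generator \(\theta\notin k\). By a \emph{form over \(F\)} we mean a nondegenerate symmetric \(F\)-bilinear form \(\beta\) on a faithful, finitely generated \(F\)-module \(V\). This amounts to a nonzero nondegenerate quadratic space over each field factor of \(F\). For \(f\in F\), set
\[\beta_f(x,y)=\Tr_{F/k}\bigl(f\beta(x,y)\bigr).\]
The trace pairing of \(F\) is nondegenerate, so \(\beta_1\) is a nondegenerate \(k\)-bilinear form. Since \(\beta_f(x,y)=\beta_1(fx,y)\), the radical of \(\beta_f\) is the kernel of \(f\) on \(V\). In particular, \(\beta_1\) and \(\beta_\theta\) are linearly independent.

\begin{definition}
The algebra \(A(\beta)\) is the vector space \(k\oplus V\oplus k^2\), with unit \(1\in k\), with
\[xy=\bigl(\beta_1(x,y),\beta_\theta(x,y)\bigr)\in k^2\qquad\text{for }x,y\in V,\]
and with all products between \(k^2\) and \(V\oplus k^2\) equal to zero.
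\end{definition}

This is a commutative local algebra of the kind described above. Its pencil is \(\{\beta_f:f\in k+k\theta\}\). The construction commutes with extension of the base field.

\begin{lemma}\label{lem:linear}
Let \((V,\beta)\) and \((V',\beta')\) be forms over \(F\), let \(\lambda\in k^\times\), and let \(g\colon V\to V'\) be a \(k\)-linear bijection. Then \(g\) is an \(F\)-linear isometry from \(\lambda\beta\) to \(\beta'\) if and only if \(g^*\beta'_1=\lambda\beta_1\) and \(g^*\beta'_\theta=\lambda\beta_\theta\). In this case \(A(\beta)\simeq A(\beta')\).
\end{lemma}

\begin{proof}
The two identities are clearly necessary, and they make the pencils equivalent. Assume that they hold. For \(x,y\in V\), we have
\[\beta'_1(\theta gx,gy)=\lambda\beta_\theta(x,y)=\lambda\beta_1(\theta x,y)=\beta'_1(g\theta x,gy).\]
Since \(\beta_1'\) is nondegenerate, \(g\) commutes with \(\theta\) and is therefore \(F\)-linear. Replacing \(x\) by \(fx\) in the first identity gives
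\[\Tr_{F/k}\bigl(f\beta'(gx,gy)\bigr)=\Tr_{F/k}\bigl(f\lambda\beta(x,y)\bigr)\]
for every \(f\in F\). Hence \(\beta'(gx,gy)=\lambda\beta(x,y)\).
\end{proof}

An isomorphism of algebras may also change the basis of the pencil. We rule this out by marking three members of the pencil.

\begin{prop}\label{prop:rigid}
Let \(\beta\) and \(\beta'\) be forms over \(F\) on the same module \(V\). Suppose that \(\theta\) has exactly three eigenvalues \(c_1,c_2,c_3\) in \(k\) on \(V\), and that their eigenspaces have pairwise different dimensions. Then \(A(\beta)\simeq A(\beta')\) if and only if \(\beta'\) is isometric to \(\lambda\beta\) for some \(\lambda\in k^\times\).
\end{prop}

\begin{proof}
One direction is Lemma~\ref{lem:linear}. Suppose that the algebras are isomorphic. Then there are \(k\)-linear automorphisms \(g\) of \(V\) and \(h\) of \(k+k\theta\) such that \(g^*\beta'_f=\beta_{h(f)}\) for all \(f\in k+k\theta\). Comparing radicals, we see that the kernels of \(f\) and \(h(f)\) on \(V\) have the same dimension.

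A nonzero element of \(k+k\theta\) has a nonzero kernel exactly when it is proportional to some \(\theta-c_i\), and the dimension of the kernel then determines \(i\). Thus each \(\theta-c_i\) is an eigenvector of \(h\). An automorphism of a plane with three pairwise non-proportional eigenvectors is a scalar \(\lambda\). Lemma~\ref{lem:linear} now applies.
\end{proof}

\subsection{The reduction}

We return to the global field \(k\) and the notation of Section~\ref{sec:encoding}. Fix three distinct elements \(c_1,c_2,c_3\in k^\times\). Over \(\Q\), take \(1,2,3\). The reduction is Algorithm~\ref{algo:reduction}.

\begin{algorithm}
\KwIn{A formula \(\Psi\) with \(n\) variables and \(m\) clauses}
\KwOut{Two \(k\)-algebras \(A\) and \(A'\)}
Compute \(a_1,\dots,a_{2n}\), and the fields \(K_j\) and scalars \(b_j\) for \(1\le j\le2m\)\;
Set \(\theta_j=\sum_{\ell\in C_j}\sqrt{[\ell]}\in K_j\)\;
Set \(F=k\times k\times k\times\prod_jK_j\) and \(\theta=(c_1,c_2,c_3,\theta_1,\dots,\theta_{2m})\)\;
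Let \(V\) be the \(F\)-module \(k^2\times k^4\times k^6\times\prod_jK_j^2\)\;
Let \(\beta\) be the form \(\langle1,-1,\dots,1,-1\rangle\) on each of the first three factors and \(\langle1,-d\rangle\) on each \(K_j^2\)\;
Let \(\beta'\) be obtained from \(\beta\) by multiplying its component on \(K_j^2\) by \(b_j\), for every \(j\)\;
\KwRet{\(A=A(\beta)\) and \(A'=A(\beta')\)}
\caption{From a formula to a pair of algebras}\label{algo:reduction}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let \(k\) be a global field of characteristic different from \(2\). Algorithm~\ref{algo:reduction} runs in deterministic polynomial time. It returns commutative local algebras \(A,A'\) of dimension \(32m+15\), with \(\m^3=0\) and \(\dim\m^2=2\), which have the following properties.
\begin{enumerate}
\item The algebras \(A\) and \(A'\) are isomorphic if and only if \(\Psi\) is satisfiable.
\item They are isomorphic over \(k_v\) for every place \(v\) of \(k\).
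\item An isomorphism between them over \(k(\sqrt d)\) can be computed in polynomial time.
\item If \(k=\Q\), their structure constants are integers of absolute value \(O((n\log n)^3)\).
\end{enumerate}
In particular, the algebra isomorphism problem over \(k\) is NP-hard.
\end{theorem}

\begin{proof}
The three square roots in \(\theta_j\) are linearly independent over \(k\). Hence \(\theta_j\) has eight distinct conjugates and generates \(K_j\). By Lemma~\ref{lem:clauses}(1), the components of \(\theta\) have pairwise distinct minimal polynomials, so \(F=k[\theta]\). The algebras are therefore well defined. We have \(\dim_kV=12+32m\), which gives their dimension.

We use the basis of \(K_j\) formed by the eight products of its three square roots. For basis elements \(\omega,\omega'\), each of \(\Tr_{K_j/k}(\omega\omega')\) and \(\Tr_{K_j/k}(\theta_j\omega\omega')\) is either zero or \(8\) times a product of at most three elements \([\ell]\). The structure constants belonging to \(K_j^2\) are these traces multiplied by \(1\), \(-d\), \(e\) or \(-de\). The remaining ones lie in a fixed finite set. Together with Lemma~\ref{lem:frame} and the estimate \(a_n=O(n\log n)\) in its proof, this gives the running time and (4).

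The eigenvalues of \(\theta\) in \(k\) are \(c_1,c_2,c_3\), with eigenspaces of dimensions \(2,4,6\). By Proposition~\ref{prop:rigid}, we have \(A\simeq A'\) if and only if \(\beta'\simeq\lambda\beta\) for some \(\lambda\in k^\times\). This condition can be checked on each factor of \(F\). On the first three it holds for every \(\lambda\), since the forms are hyperbolic. On \(K_j\) it reads \(b_j\langle1,-d\rangle\simeq\lambda\langle1,-d\rangle\), which is \eqref{eq:descent} by Fact~\ref{fact:quat}. Theorem~\ref{thm:descent} now gives (1).

In the same way, the last assertion of Theorem~\ref{thm:descent} shows that \(\beta'\) and \(\lambda_v\beta\) are isometric over \(F\otimes_kk_v\). Lemma~\ref{lem:linear}, applied over \(k_v\), gives (2).

Over \(k(\sqrt d)\), we have \(x^2-dy^2=(x+\sqrt d\,y)(x-\sqrt d\,y)\). On the component belonging to \(K_j\), multiply the coordinate \(x+\sqrt d\,y\) by \(b_j\) and fix the coordinate \(x-\sqrt d\,y\). With the identity on the first three components, this is an isometry from \(\beta'\) to \(\beta\). Extending it by the identity on \(k\oplus k^2\) gives (3).
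\end{proof}

\begin{cor}
Unless \(\NP\subseteq\BQP\), no polynomial-time quantum algorithm decides isomorphism of \(k\)-algebras, or finds an isomorphism when one exists. This remains true if an isomorphism over \(k(\sqrt d)\) is supplied. Unless the polynomial hierarchy collapses, the decision problem is not in \(\coAM\).
\end{cor}

\begin{proof}
A search algorithm gives a decision algorithm: run it for its allotted time and check the output. The statements then follow from Theorem~\ref{thm:main} and \cite{BHZ}.
\end{proof}

\begin{remark}
The failure of the \(S\)-unit method can be seen without any assumption from complexity theory. Let \(k=\Q\) and \(n\ge3\). Condition \eqref{eq:descent} is the system of norm equations \(\lambda=b_jN_{K_j(i)/K_j}(z_j)\). The fields \(K_j(i)\) have degree \(16\) and discriminant \(n^{O(1)}\). Hence primes of size \(n^{O(1)}\) account for their ramification and generate their class groups.

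For each of the \(2^n-2\) nonconstant assignments \(\alpha\), take a formula with \(O(n)\) clauses whose only solution is \(\alpha\). The places \(\infty\) and \(2\) correspond to constant assignments, so they are not satisfying. By the proof of Theorem~\ref{thm:descent}, every solution \(\lambda\) then has odd valuation at some odd satisfying prime. By the proof of Lemma~\ref{lem:satisfying}, a given prime is satisfying for at most two of these formulas. So for one of them, every solution involves a prime of size at least \(2^n-1\).
\end{remark}

\subsection{A matching upper bound over \texorpdfstring{\(\Q\)}{Q}}\label{sec:upper}

Let \(\mathcal C\) be the class of \(\Q\)-algebras isomorphic to some \(A(\beta)\), where \(F=\Q[\theta]\) is any \'etale algebra of dimension at least \(3\) and \(\beta\) is any form over \(F\).

Such a presentation can be recovered from structure constants by linear algebra. First compute the radical and the pencil. A basis \((\gamma,\gamma')\) of the pencil with \(\gamma\) nondegenerate defines a self-adjoint operator \(\theta\) by \(\gamma'(x,y)=\gamma(\theta x,y)\). Another such basis replaces \(\theta\) by a fractional linear transform, so \(F=\Q[\theta]\) does not depend on the basis. If \(F\) is \'etale, the rule
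\[\Tr_{F/\Q}\bigl(f\beta(x,y)\bigr)=\gamma(fx,y)\qquad(f\in F)\]
defines a form \(\beta\) over \(F\) with \((\beta_1,\beta_\theta)=(\gamma,\gamma')\). In particular, membership in \(\mathcal C\) can be tested in polynomial time.

\begin{lemma}\label{lem:small}
Assume GRH. Let \(\beta,\beta'\) be forms over an \'etale \(\Q\)-algebra \(F\). If \(\beta'\simeq\lambda\beta\) for some \(\lambda\in\Q^\times\), then this holds for an integer \(\lambda\) whose length is polynomial in the size of \(F\), \(\beta\) and \(\beta'\).
\end{lemma}

\begin{proof}
Decompose \(F\) into fields \(E_j\), defined by monic integer polynomials. Diagonalise the components \(\varphi_j,\varphi'_j\) of the two forms, with integral entries. Let \(S\) be the set of primes dividing \(2\), the discriminant of one of the polynomials, or the norm of one of the entries. The product of the primes in \(S\) has polynomial length.

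We may assume that \(\lambda\) is a squarefree integer. Write \(\lambda=\lambda_0p_1\cdots p_r\), where the prime factors of \(\lambda_0\) lie in \(S\) and the \(p_i\) do not. If \(r=0\), we are done, so suppose that \(r>0\).

At a place of \(E_j\) above \(p_i\), the entries of \(\varphi_j\) and \(\varphi'_j\) are units and \(\lambda\) is a uniformiser. By Springer's theorem on residue forms \cite[Chapter VI]{Lam}, the isometry \(\varphi'_j\simeq\lambda\varphi_j\) forces both forms to be hyperbolic there. So they have even dimension. It follows that they have the same signed determinant \(\delta_j\) modulo squares of \(E_j\).

Call a prime \(p\notin S\) \emph{good} if, for all \(j\), the element \(\delta_j\) is a square at every place of \(E_j\) above \(p\). Equivalently, all the forms are hyperbolic at these places. The \(p_i\) are good. Let \(\mu\) be the product of \(\lambda_0\) and any list of good primes. Then \(\varphi'_j\simeq\mu\varphi_j\) at each place above a prime \(p\notin S\). Indeed, if \(p\) is good, both sides are hyperbolic. Otherwise both sides have unit entries, and they have the same dimension and determinant. By the Hasse--Minkowski theorem, we therefore have \(\beta'\simeq\mu\beta\) as soon as \(\mu\) and \(\lambda\) have the same image in
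\[G=\prod_{v\in S\cup\{\infty\}}\Q_v^\times/\Q_v^{\times2}.\]
This is an \(\F_2\)-vector space of dimension \(2|S|+2\). By discarding some of the \(p_i\), we may thus assume that \(r\le2|S|+2\).

Let \(M\) be the smallest Galois number field containing all the \(E_j(\sqrt{\delta_j})\), the number \(\sqrt{-1}\), and \(\sqrt q\) for each \(q\in S\). Its set of ramified primes is \(S\), and its degree is at most \((2\dim F)!\,2^{|S|+1}\). The Frobenius class of a prime \(p\notin S\) determines whether \(p\) is good. By quadratic reciprocity, it also determines the image of \(p\) in \(G\). We may therefore replace each \(p_i\) by the least prime with the same Frobenius class. By Fact~\ref{fact:LO}, these primes have polynomial length.
\end{proof}

\begin{theorem}\label{thm:complete}
Assuming GRH, the isomorphism problem for algebras in \(\mathcal C\) is NP-complete.
\end{theorem}

\begin{proof}
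Hardness is Theorem~\ref{thm:main}. For membership in \(\NP\), compute presentations \((F,\theta,\beta)\) and \((F',\theta',\beta')\) of the two algebras, and suppose that the algebras are isomorphic. Then some basis \((\beta'_{r+s\theta'},\beta'_{t+u\theta'})\) of the second pencil pulls back to \((\lambda\beta_1,\lambda\beta_\theta)\), where \(\lambda\in\Q^\times\) and \((r,s,t,u)\) is a primitive integer vector.

The map \(z\mapsto(t+uz)/(r+sz)\) sends the complex eigenvalues of \(\theta'\) bijectively to those of \(\theta\). There are at least three of them, and a fractional linear map is determined by its values at three points. Thus \((r:s:t:u)\) is given by fixed polynomials in six of these eigenvalues. The eigenvalues have polynomially bounded logarithmic height, so \((r,s,t,u)\) has polynomial length.

Recompute the presentation of the second algebra from this basis of its pencil. Its new generator is conjugate to \(\theta\) as an operator, so we may identify its \'etale algebra with \(F\). By Lemma~\ref{lem:linear}, the new form \(\beta''\) is isometric to \(\lambda\beta\). By Lemma~\ref{lem:small}, we may replace \(\lambda\) by an integer of polynomial length.

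The certificate consists of \((r,s,t,u)\), this integer \(\lambda\), and the certificates of Fact~\ref{fact:isometry} for \(\beta''\simeq\lambda\beta\) on each field factor of \(F\). The verifier recomputes the second presentation, checks that the two generators have the same minimal polynomial, and checks the isometry certificates. If it accepts, the algebras are isomorphic by Lemma~\ref{lem:linear}.
\end{proof}

\section{Other isomorphism problems}\label{sec:other}

Reductions between several of the problems below are known \cite{AS06,GQ}. We give direct arguments which are valid over \(k\). The first is due to Albert \cite{Albert}, and the recovery of a ring from its Heisenberg group goes back to Mal'cev \cite{Malcev}.

\begin{theorem}\label{thm:other}
Let \(k\) be a global field of characteristic different from \(2\). The following problems are NP-hard.
\begin{enumerate}
\item Isomorphism of \(3\)-tensors over \(k\), under independent changes of basis in the three factors.
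\item Equivalence of cubic forms over \(k\), under linear changes of variables.
\item Isomorphism of nilpotent Lie algebras of class \(2\) over \(k\).
\item Isomorphism of algebras \(M_r(k)\) equipped with an ordered pair of orthogonal involutions.
\item Conjugacy in the groups \(\GSp_{2r}(k)\) of symplectic similitudes.
\end{enumerate}
Abstract commensurability of finitely generated torsion-free nilpotent groups of class \(2\), given by unitriangular integer matrices, is also NP-hard.
\end{theorem}

\begin{proof}
We keep the notation of Algorithm~\ref{algo:reduction}.

\emph{Tensors.} Take the multiplication tensors of \(A\) and \(A'\). They are isomorphic if the algebras are. Conversely, let \(f,g,h\colon A\to A'\) be linear bijections with \(f(x)g(y)=h(xy)\). Then \(h(x)=f(x)g(1)=f(1)g(x)\). Since \(h\) is surjective, \(f(1)\) and \(g(1)\) are units, and so is \(h(1)\). We get \(h(x)h(y)=h(1)h(xy)\). Thus \(x\mapsto h(1)^{-1}h(x)\) is an isomorphism of algebras.

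\emph{Cubic forms.} On \(V\oplus k^2\), consider
\[P(x,s,t)=s\beta_1(x,x)+t\beta_\theta(x,x),\]
and define \(P'\) from \(\beta'\) in the same way. Equivalent pencils give equivalent cubic forms.

For the converse, we first show that \(V\) is the only subspace of codimension \(2\) on which \(P\) vanishes. Another such subspace \(W\) would contain a vector \((x_0,s_0,t_0)\) with \((s_0,t_0)\ne(0,0)\). Put \(\gamma=\beta_{s_0+t_0\theta}\). For \(x\in W\cap V\), the vectors \(x_0\) and \(x_0\pm x\) are isotropic for \(\gamma\), so \(\gamma(x,x)=0\). Thus \(\gamma\) vanishes on a subspace of codimension at most \(2\) in \(V\), and has rank at most \(4\). But its rank is at least \(\dim V-6\ge38\), a contradiction. The same holds for \(P'\).

An equivalence between \(P\) and \(P'\) therefore has the form
\[(x,s,t)\mapsto\bigl(gx+l(s,t),h(s,t)\bigr),\]
with \(g\) and \(h\) invertible. Comparing the terms of degree \(2\) in \(x\) shows that \(g\) is an equivalence of the pencils. Hence \(A\simeq A'\).

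\emph{Lie algebras.} Let \(\mathfrak h(A)\) be the \(k\)-Lie algebra \(Ae_1\oplus Ae_2\oplus Az\), with the \(A\)-bilinear bracket for which \([e_1,e_2]=z\) and \(z\) is central. Its centre is \(Az\). Consider the maps \(\psi\in\End_k(Az)\) for which there is \(\phi\in\End_k(\mathfrak h(A))\) with \(\psi[x,y]=[\phi x,y]\) for all \(x,y\). Multiplication by any element of \(A\) is such a map. Conversely, any such \(\psi\) satisfies
\[\psi(az)=[\phi e_1,ae_2]=a[\phi e_1,e_2]=a\psi(z).\]
So these maps form an algebra isomorphic to \(A\), defined in terms of the \(k\)-Lie algebra alone. Therefore \(\mathfrak h(A)\simeq\mathfrak h(A')\) if and only if \(A\simeq A'\).

\emph{Involutions.} The element \(\theta\) is invertible, so \(\beta_1\) and \(\beta_\theta\) are nondegenerate. Take their adjoint involutions on \(\End_k(V)\), and those of \(\beta'_1\) and \(\beta'_\theta\). Automorphisms of \(\End_k(V)\) are inner, and an involution determines its form up to a scalar. Hence an isomorphism of the two pairs gives an equivalence of the pencils, and so \(A\simeq A'\). Conversely, if \(A\simeq A'\), the isometry given by Proposition~\ref{prop:rigid} conjugates one pair to the other.

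\emph{Conjugacy.} Let \(K=\prod_jK_j\) and \(L=K\otimes_kk(\sqrt d)\). Denote by a bar the involution of \(L\) which fixes \(K\) and negates \(\sqrt d\). Let \(\eta\in L\) have components \(\eta_j=(1+\theta_j)\sqrt d\). Each \(\eta_j\) is a sum of square roots of the four independent square classes \(d\) and \(d[\ell]\) for \(\ell\in C_j\), so it generates \(K_j(\sqrt d)\). These sets of four classes differ for different \(j\), and square roots of distinct square classes are linearly independent over \(k\). So the \(\eta_j\) have distinct minimal polynomials, and \(k[\eta]=L\). Since \(\bar\eta=-\eta\), the element \(u=(1+\eta)/(1-\eta)\) satisfies \(u\bar u=1\). It also generates \(L\).

For \(c\in K^\times\), the form \(\omega_c(x,y)=\Tr_{L/k}(c\sqrt d\,x\bar y)\) is alternating and nondegenerate, and multiplication by \(u\) preserves it. Let \(U_c\) be the matrix of \(u\) in a symplectic basis for \(\omega_c\). Put \(b=(b_j)_j\). The matrices \(U_1\) and \(U_b\) are conjugate in \(\GSp_{32m}(k)\) if and only if some \(k\)-linear automorphism of \(L\) commutes with \(u\) and pulls \(\omega_b\) back to \(\lambda\omega_1\), for some \(\lambda\in k^\times\). An automorphism commuting with \(u\) is multiplication by an element \(z\in L^\times\), and the condition becomes \(bz\bar z=\lambda\). By Fact~\ref{fact:quat} and Theorem~\ref{thm:descent}, this equation is solvable exactly when \(\Psi\) is satisfiable.

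\emph{Nilpotent groups.} Let \(k=\Q\). By Theorem~\ref{thm:main}(4), the given bases of \(A\) and \(A'\) span rings \(\Lambda\) and \(\Lambda'\) over \(\Z\). Take the groups of upper unitriangular \(3\times3\) matrices over \(\Lambda\) and over \(\Lambda'\), written as integer matrices through the regular representation. Their rational Mal'cev Lie algebras are \(\mathfrak h(A)\) and \(\mathfrak h(A')\). Two finitely generated torsion-free nilpotent groups are commensurable exactly when these Lie algebras are isomorphic \cite[Chapter 6]{Segal}. The result follows from the case of Lie algebras.
\end{proof}

\end{document}
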